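\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathcal R}
\newcommand{\Lev}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the critical points of $p$-harmonic functions\\ and a problem of Lewis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\footnotetext{\emph{Key words:} $p$-harmonic function, critical point,
polynomial solution, minimal surface equation. MSC2020: 35J92, 31C45,
35B65, 35C11, 53A10.}

\begin{abstract}
We prove that $p$-harmonic polynomials are affine, in every dimension
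and for every $1<p<\infty$ with $p\neq 2$. This solves a problem
raised by Lewis in 1980 and shows that a $p$-harmonic function never
has a nonconstant Taylor polynomial at a critical point. The proof
also shows that polynomial solutions of the minimal surface equation
are affine in every dimension.
\end{abstract}

\section{Introduction}

Harmonic functions are real analytic, and their behavior near a
critical point is described by the first nonconstant term of the
Taylor series, a homogeneous harmonic polynomial of degree at least
two.

It is natural to ask how much of this remains true for the
$p$-laplacian, $1<p<\infty$. A continuous function
$u\in W^{1,p}_{loc}(\Omega)$, where $\Omega\subset\R^d$ is a domain
and $d\geq 2$, is called $p$-harmonic if
$$
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0
$$
in the weak sense. Such a function has a locally H\"older continuous
gradient (\cite{DiB}, \cite{Le83}). In the set $\{\nabla u\neq 0\}$ it
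is real analytic (see \cite{Le77}) and satisfies
\begin{equation}\label{plap}
|\nabla u|^2\triangle u+(p-2)\triangle_\infty u=0,
\qquad\text{where}\quad
\triangle_\infty u=\sum_{i,j=1}^d u_{x_i}u_{x_j}u_{x_ix_j}.
\end{equation}
Many local questions therefore reduce to the critical points. An
example is the asymptotic mean value property
\begin{equation}\label{AMVP}
u(x)=\frac{p-2}{2(p+d)}\Big(\sup_{B(x,r)}u+\inf_{B(x,r)}u\Big)
+\frac{d+2}{p+d}\fint_{B(x,r)}u+o(r^2),
\end{equation}
which characterizes $p$-harmonicity when it is read in the viscosity
sense (\cite{MPR}). At a noncritical point (\ref{AMVP}) is a
consequence of Taylor's formula. The subject of this paper is what
Taylor's formula can say at a critical point.

\medskip

In the plane, critical points are described by the hodographic
expansion of Iwaniec and Manfredi (\cite{IM}). With its help,
(\ref{AMVP}) was shown to hold at every point by Lindqvist and
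Manfredi (\cite{LM}) for $p<9.52\ldots$ and by Arroyo and Llorente
(\cite{AL}) for all $p$. No such expansion is available if $d\geq 3$,
and Arroyo, Calder and Parviainen (\cite{ACP}) have recently found
critical points in space at which (\ref{AMVP}) fails.

In 1980 Lewis (\cite{Le80}) proved that, for $p\neq 2$, a nonconstant
real analytic $p$-harmonic function in a planar domain has no critical
points, and raised the corresponding problem in higher dimensions. It
amounts to deciding whether there is a homogeneous $p$-harmonic
polynomial of degree $m\geq 2$. The known cases are due to Lewis,
Tkachev, Lewis and Vogel and, very recently, Manfredi and Sobral.

\begin{theorem*}
Let $1<p<\infty$, $p\neq 2$. There is no real homogeneous $p$-harmonic
polynomial of degree $m\geq 2$ in $\R^d$ if $d=2$ or $m=2$
(\cite{Le80}); if $m=3$ (\cite{Tk}); if $m=4$, or $m=5$ and $d=3$
(\cite{LV}); or if $d\geq 3$ and $p\geq d-\frac1{13}$ (\cite{MS}).
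\end{theorem*}

Our main result solves the problem with no restriction on the degree,
the dimension or the exponent.

\begin{thm}\label{main}
Let $d\geq 2$ and $1<p<\infty$, $p\neq 2$.
\begin{itemize}
\item[(a)] Every real $p$-harmonic polynomial in $\R^d$ is affine.
\item[(b)] Let $u$ be $p$-harmonic in $\Omega\subset\R^d$ and let
$\nabla u(x_0)=0$. If $k\geq 1$ and $T$ is a polynomial of degree at
most $k$ such that $u(x_0+x)=T(x)+o(|x|^k)$ as $x\to 0$, then $T$ is
constant.
\end{itemize}
In particular, a $p$-harmonic function $u$ is real analytic near a
point $x$ if and only if $\nabla u(x)\neq 0$ or $u$ is constant near
$x$.
\end{thm}

In the plane, the expansion of \cite{IM} ties the smoothness of $u$ to
the rate at which its gradient vanishes. Theorem \ref{main} gives the
following version of this fact in any dimension. It is false for
$p=2$, as $u=x_1x_2$ shows.

\begin{thm}\label{reg}
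Let $u$ be $p$-harmonic in $\Omega\subset\R^d$, where $1<p<\infty$,
$p\neq 2$. Let $k\geq 2$ be an integer and $0<\alpha\leq 1$. Then
$u\in C^{k,\alpha}_{loc}(\Omega)$ if and only if
$|\nabla u|^{1/(k+\alpha-1)}$ is locally Lipschitz in $\Omega$.
\end{thm}

The method also applies to (\ref{plap}) with $p=1$, which is the
equation satisfied by the leading term of a polynomial solution of the
minimal surface equation
\begin{equation}\label{MSE}
(1+|\nabla u|^2)\triangle u-\triangle_\infty u=0.
\end{equation}
Bombieri, De Giorgi and Giusti (\cite{BDG}) constructed nonaffine
entire solutions of (\ref{MSE}) for $d\geq 8$, and it is an old
question whether such a solution can be a polynomial. Guo (\cite{Guo})
obtained strong restrictions on a possible example, among them that
its degree is at least four. As far as we know, the general case has
remained open.

\begin{thm}\label{minimal}
For every $d\geq 2$, every real polynomial solution of (\ref{MSE}) in
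$\R^d$ is affine.
\end{thm}

The three theorems rest on one algebraic statement. If a polynomial
$P$ solves (\ref{plap}) with $p\neq 2$ then $|\nabla P|^2$ divides
$\triangle_\infty P$, a condition in which $p$ no longer appears. We
will determine all real homogeneous polynomials with this property
(Proposition \ref{classification}). In complex terms, the condition
says that $\nabla P$ is tangent to the cone in $\C^d$ on which
$\sum_j P_{z_j}^2$ vanishes. The main step is to prove that $P$
vanishes on this cone. This is done by means of a minimum principle
for the quotient of the Lie norm of $\C^d$ and $|P|^{1/m}$, where $m$
is the degree of $P$.

\section{The isotropic cone of $P$}

For $a,b\in\C^d$ we write $a\cdot b=\sum_j a_jb_j$, without
conjugation, and $|a|^2=a\cdot\overline a$. A vector $a$ is called
isotropic if $a\cdot a=0$. Polynomials are regarded as functions on
$\C^d$, $\nabla$ is their holomorphic gradient, and divisibility and
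irreducibility refer to the ring $\C[z_1,\dots,z_d]$. By the
Nullstellensatz, an irreducible polynomial divides every polynomial
that vanishes on its zero set.

In Sections 2 and 4, $P$ is a nonzero homogeneous polynomial of degree
$m\geq 1$ with real coefficients, and
$$
Q=\nabla P\cdot\nabla P .
$$
Thus $Q$ is a nonzero homogeneous polynomial of degree $2m-2$, all the
factors of $P$ and $Q$ are homogeneous, and
$2\triangle_\infty P=\nabla P\cdot\nabla Q$. We call $\{Q=0\}$ the
isotropic cone of $P$.

\begin{lem}\label{tangent}
If $Q$ divides $\triangle_\infty P$, then every irreducible factor $f$
of $Q$ divides $\nabla P\cdot\nabla f$.
\end{lem}

\begin{proof}
Write $Q=f^nR$, where $n\geq 1$ and $f$ does not divide $R$. Then
$f^n$ divides
$$
\nabla P\cdot\nabla Q=nf^{n-1}R\,\nabla P\cdot\nabla f
+f^n\,\nabla P\cdot\nabla R,
$$
so $f$ divides $R\,\nabla P\cdot\nabla f$, and hence
$\nabla P\cdot\nabla f$.
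\end{proof}

Next we compute the multiplicity in $Q$ of a factor of $P$. The proof
uses the classical fact that a hypersurface with isotropic normals is
ruled by straight lines.

\begin{lem}\label{multiplicity}
Let $f$ be an irreducible factor of $P$ of multiplicity $k\geq 1$. The
multiplicity of $f$ in $Q$ is $2k-1$ if $f$ divides
$\nabla f\cdot\nabla f$, and it is $2k-2$ otherwise.
\end{lem}

\begin{proof}
Write $P=f^kg$, where $f$ does not divide $g$. Then
$$
Q=f^{2k-2}\big(k^2g^2\,\nabla f\cdot\nabla f
+2kfg\,\nabla f\cdot\nabla g+f^2\,\nabla g\cdot\nabla g\big),
$$
which settles the second case. Suppose now that
$\nabla f\cdot\nabla f=\sigma f$ for a polynomial $\sigma$, possibly
zero. Then
$$
Q=f^{2k-1}\big(kg\,(k\sigma g+2\nabla f\cdot\nabla g)
+f\,\nabla g\cdot\nabla g\big),
$$
and we have to rule out that
\begin{equation}\label{bad}
k\sigma g+2\nabla f\cdot\nabla g=0\qquad\text{on } V=\{f=0\}.
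\end{equation}

Assume (\ref{bad}), and let $z\in V$ be a point where $g(z)\neq 0$ and
$a=\nabla f(z)\neq 0$. Solve $\gamma'=\nabla f(\gamma)$, $\gamma(0)=z$,
for small complex times. Since
$(f\circ\gamma)'=(\sigma f)\circ\gamma$, the curve $\gamma$ stays in
$V$. Differentiating $\nabla f\cdot\nabla f=\sigma f$ we get
\begin{equation}\label{geodesic}
D^2f\,\nabla f=\frac\sigma2\,\nabla f\qquad\text{on }V.
\end{equation}
Therefore $\gamma''=\frac12\sigma(\gamma)\gamma'$, and $\gamma$
parametrizes a neighborhood of $z$ in the complex line
$\{z+\tau a:\tau\in\C\}$. It follows that the whole line lies in $V$
and that
$$
\nabla f(z+\tau a)=\lambda(\tau)\,a
$$
for a polynomial $\lambda$ with $\lambda(0)=1$. On this line
(\ref{geodesic}) says that $\sigma=2\lambda'$, and (\ref{bad}) becomes
$$
\frac{d}{d\tau}\Big(\lambda(\tau)^k\,g(z+\tau a)\Big)=0.
$$
A product of polynomials is a nonzero constant only if all of them are
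constant. Hence $\sigma(z)=0$, and $\nabla f(z)\cdot\nabla g_1(z)=0$
for every factor $g_1$ of $g$. The points $z$ under consideration are
Zariski dense in $V$, so
\begin{equation}\label{divides}
f\ \text{ divides }\ \sigma\ \text{ and }\ \nabla f\cdot\nabla g_1,
\quad\text{for every factor $g_1$ of $g$.}
\end{equation}

Comparing degrees we find that $\sigma=0$, that is,
$\nabla f\cdot\nabla f=0$. In particular $f$ is not a constant
multiple of a real polynomial. Let $f^*$ be the polynomial whose
coefficients are the conjugates of those of $f$. It is irreducible, it
is not proportional to $f$, and it divides the real polynomial $P$.
Thus $f^*$ divides $g$ and, by (\ref{divides}), $f$ divides
$W=\nabla f\cdot\nabla f^*$. Since $W$ has real coefficients, $f^*$
divides $W$ too, and so does $ff^*$. But
$\deg W\leq 2\deg f-2$, so $W=0$. This is impossible, because
$W=|\nabla f|^2$ on $\R^d$ and $f$ is not constant.
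\end{proof}

\section{Minimum points on a singular hypersurface}

We will minimize a function on a component of the isotropic cone, and
the minimum may be attained at a singular point. In this section we
show that the usual first and second order conditions survive there in
a weak form.

For a real function $\psi$ of class $C^2$ in an open subset of $\C^d$,
the complex gradient and the Levi form are
$$
\partial\psi=\Big(\frac{\partial\psi}{\partial z_1},\dots,
\frac{\partial\psi}{\partial z_d}\Big),\qquad
\Lev\psi(z;v)=\sum_{j,k=1}^d
\frac{\partial^2\psi}{\partial z_j\partial\overline z_k}(z)\,
v_j\overline v_k .
$$
Let $f$ be an irreducible polynomial and $V=\{f=0\}$. If $z\in V$ and
$\nabla f(z)\neq 0$, we put $T_zV=\{v:\nabla f(z)\cdot v=0\}$. A
\emph{limiting tangent hyperplane} of $V$ at $z_0$ is a limit of
hyperplanes $T_{z_j}V$ along a sequence of such points $z_j\to z_0$.
By a diagonal argument, the limiting tangent hyperplanes at $z_0$ form
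a compact set.

From now on $a\lesssim b$ means that $a\leq Cb$, with a constant $C$
whose dependence is specified in each proof.

The first order part of the next lemma is close to known results on
limits of tangent spaces (see \cite{LT}). The logarithmic term that
keeps the minimum away from the singular set is a standard device in
complex geometry.

\begin{lem}\label{singmin}
Let $z_0\in V$, let $\psi$ be a real $C^2$ function in a neighborhood
of $z_0$ in $\C^d$, and suppose that $\psi|_V$ has a local minimum at
$z_0$. Then there is a limiting tangent hyperplane $T$ of $V$ at $z_0$
such that
\begin{equation}\label{conditions}
\partial\psi(z_0)\cdot v=0\quad\text{and}\quad\Lev\psi(z_0;v)\geq 0
\qquad\text{for all }v\in T.
\end{equation}
\end{lem}

\begin{proof}
The statement is invariant under complex affine changes of variables.
We may assume that $z_0=0$ and $\psi(0)=0$ and, writing
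$z=(w,t)\in\C^{d-1}\times\C$, that neither the lowest nor the highest
homogeneous part of $f$ vanishes at $(0,1)$. The condition on the
highest part makes $f$ monic in $t$, up to a constant factor. Since
$f$ is irreducible, its discriminant $F(w)$ with respect to $t$ is a
nonzero polynomial. Let $\mu\geq 0$ be the order of $F$ at the origin,
and fix $w_0\neq 0$ at which the homogeneous part of $F$ of degree
$\mu$ does not vanish.

The condition on the lowest part gives $|t|\leq C_0|w|$ on $V$ near
the origin. Choose $U=\{|w|\leq a,\ |t|\leq b\}$ with $C_0a<b$, so
small that this inequality and $\psi\geq 0$ hold on $V\cap U$. For
$|w|\leq a$ the polynomial $f(w,\cdot)$ has no zeros on $|t|=b$. By
the residue theorem, the number of its zeros in $|t|<b$, counted with
multiplicity, is a positive constant, and their sum is a holomorphic
function of $w$ which vanishes at $w=0$.

Fix $\varepsilon>0$ and put $\psi_\varepsilon=\psi+\varepsilon|z|^2$
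and $\Lambda(z)=2\,\partial\psi(0)\cdot z$. Then
\begin{equation}\label{taylor}
\psi_\varepsilon=\Re\Lambda+O(|z|^2)\ \text{ in }U,\qquad
\psi_\varepsilon\geq\varepsilon|z|^2\ \text{ on }V\cap U.
\end{equation}
For small $r>0$, let $z_r=(w_r,t_r)$ be a minimum point on the compact
set $V\cap U$ of the lower semicontinuous function
$$
\Phi_r(z)=\frac{\psi_\varepsilon(z)}{r^2}-\log\frac{|F(w)|}{r^\mu}.
$$
We claim that, with constants independent of $r$,
\begin{equation}\label{location}
|z_r|\lesssim r,\qquad \psi_\varepsilon(z_r)\lesssim r^2,\qquad
r^\mu\lesssim|F(w_r)|.
\end{equation}
Indeed, the sum of the values of $\Lambda$ at the points of $V\cap U$
above $w$, counted with multiplicity, is holomorphic in $w$ and
vanishes at $w=0$. Its mean value on the circle $w=re^{i\theta}w_0$ is
therefore zero, so $\Re\Lambda\leq 0$ at some point of $V\cap U$ above
this circle. At that point $\psi_\varepsilon\lesssim r^2$ and
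$r^\mu\lesssim|F|$. Consequently $\Phi_r(z_r)\leq C$. Since
$|F(w)|\lesssim|z|^\mu$, it follows from (\ref{taylor}) that
$$
\varepsilon\,\frac{|z_r|^2}{r^2}-\mu\log^+\frac{|z_r|}{r}\leq C',
$$
which gives the first estimate in (\ref{location}). Both terms of
$\Phi_r(z_r)$ are then bounded below. Hence both are bounded above,
and the claim follows.

We have $|\nabla F(w)|\lesssim r^{\mu-1}$ for $|w|\lesssim r$. By
(\ref{location}), $F$ has no zeros in a ball $B$ with center $w_r$ and
radius $cr$, where $c>0$ does not depend on $r$. Over $B$ the zeros of
$f(w,\cdot)$ are simple and are given by holomorphic functions of $w$.
The one through $z_r$ defines a holomorphic map
$$
\gamma:B\to V\cap U,\qquad \gamma(w)=(w,t(w)),\qquad
\gamma(w_r)=z_r,\qquad |\gamma|\lesssim r .
$$
Moreover $\nabla f(z_r)\neq 0$, and $T_{z_r}V$ is the image of
$D\gamma(w_r)$. The function $\Phi_r\circ\gamma$ has a minimum at
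$w_r$ and $\log|F|$ is pluriharmonic in $B$, so
\begin{equation}\label{second}
\Lev\psi(z_r;v)\geq-\varepsilon|v|^2\qquad\text{for }v\in T_{z_r}V.
\end{equation}
By (\ref{taylor}) and (\ref{location}), for a suitable constant $C$
the harmonic function $\Re\Lambda\circ\gamma+Cr^2$ is nonnegative in
$B$ and is $O(r^2)$ at the center. By Harnack's gradient estimate its
gradient at the center is $O(r)$. Since $\Lambda\circ\gamma$ is
holomorphic and $D\gamma(w_r)$ does not decrease lengths,
\begin{equation}\label{first}
|\Lambda(v)|\lesssim r|v|\qquad\text{for }v\in T_{z_r}V.
\end{equation}

Let $r\to 0$ along a sequence for which $T_{z_r}V$ converges. By
(\ref{second}) and (\ref{first}) we obtain a limiting tangent
hyperplane at the origin on which $\Lambda=0$ and
$\Lev\psi(0;v)\geq-\varepsilon|v|^2$. A limit point of these
hyperplanes as $\varepsilon\to 0$ satisfies (\ref{conditions}).
\end{proof}

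\section{The minimum principle for the Lie norm}

Put $\rho(z)=z\cdot z$ and
$$
\RR=\{cx\ :\ c\in\C,\ x\in\R^d\}.
$$
If $z=x+iy$ then $|z|^4-|\rho|^2=4\big(|x|^2|y|^2-(x\cdot y)^2\big)$,
which is nonnegative and vanishes exactly on $\RR$. The Lie norm $L$
(see \cite{Dr}) is given by
$$
L(z)^2=|z|^2+\sqrt{|z|^4-|\rho(z)|^2}.
$$
It is continuous in $\C^d$ and smooth in $\C^d\setminus\RR$, and it
satisfies $L(cz)=|c|L(z)$ and $|z|^2\leq L^2\leq 2|z|^2$. The reason
for using it is that its complex gradient is isotropic. This is a form
of the eikonal equation known from the theory of Grauert tubes
(\cite{GS}), and we verify it directly.

\begin{lem}\label{Lie}
Let $\ell=\partial\log L^2$. At every point
$z\in\C^d\setminus\RR$,
\begin{equation}\label{null}
\ell\cdot\ell=0,\qquad \ell\cdot z=1,
\end{equation}
and
\begin{equation}\label{kernel}
\Lev(\log L^2)(z;v)=\Lev(\log L^2)(z;v-\ell)
\qquad\text{for all }v\in\C^d.
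\end{equation}
\end{lem}

\begin{proof}
Let $N=|z|^2$ and $S=\sqrt{N^2-|\rho|^2}$. Then
$\partial N=\overline z$ and
$\partial S=(N\overline z-\overline\rho z)/S$, so
$$
\ell=\frac{(N+S)\overline z-\overline\rho z}{S(N+S)}.
$$
The product of the numerator with itself is
$$
\overline\rho\,\big((N+S)^2-2N(N+S)+|\rho|^2\big)
=\overline\rho\,(S^2-N^2+|\rho|^2)=0,
$$
and its product with $z$ is $N(N+S)-|\rho|^2=S(N+S)$. This proves
(\ref{null}). Differentiating $\ell\cdot\ell=0$ with respect to
$\overline z_k$ we get
$$
\sum_{j=1}^d\ell_j\,
\frac{\partial^2\log L^2}{\partial z_j\partial\overline z_k}=0,
\qquad k=1,\dots,d.
$$
Thus $\ell$ belongs to the kernel of the hermitian form
$\Lev(\log L^2)$, which gives (\ref{kernel}).
\end{proof}

We now come to the main step. The exponential perturbation in the
proof is modeled on Hopf's proof of the strong maximum principle.

\begin{prop}\label{key}
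Let $f$ be an irreducible factor of $Q$ which divides
$\nabla P\cdot\nabla f$. Then $f$ divides $P$.
\end{prop}

\begin{proof}
Let $V=\{f=0\}$ and suppose, for a contradiction, that
$V'=V\setminus\{P=0\}$ is not empty. Observe that
\begin{equation}\label{noreal}
V'\cap\RR=\emptyset .
\end{equation}
Indeed, if $Q(cx)=0$ with $c\neq 0$ and $x\in\R^d$, then the real
vector $\nabla P(x)$ is isotropic. It is therefore zero, and
$P(cx)=0$ by Euler's identity.

The function
$$
\varphi=\log L^2-\frac1m\log|P|^2
$$
is continuous in $\{P\neq 0\}$ and invariant under $z\mapsto cz$,
$c\in\C\setminus\{0\}$. On the unit sphere it tends to $+\infty$ as
$P\to 0$. Hence it has a minimum value $\varphi_0$ on $V'$, and
$$
K=\{z\in V'\ :\ |z|=1,\ \varphi(z)\leq\varphi_0+1\}
$$
is compact. By (\ref{noreal}), $\varphi$ is smooth near $K$, and there
$$
\partial\varphi=\ell-\zeta,\quad\text{where }\
\zeta=\frac{\nabla P}{mP},\qquad\text{and}\qquad
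\Lev\varphi=\Lev(\log L^2).
$$

Let $h=\rho\,P^{-2/m}$, for any local branch of the power. Then
\begin{equation}\label{gradh}
\nabla h=2P^{-2/m}(z-\rho\,\zeta).
\end{equation}
The function $|h|^2$ does not depend on the branch, is smooth in
$\{P\neq 0\}$ and is invariant under $z\mapsto cz$. Define
$$
\psi=\varphi-\eta\,e^{A|h|^2},
$$
where $A>0$ will be fixed at the end and $\eta>0$ is sufficiently
small in terms of $A$. In the rest of the proof the constants depend
on $P$ and $f$, but not on $A$ or $\eta$.

Let $z_0$ be a minimum point of $\psi$ on $K$. Then
$\psi(z_0)\leq\varphi_0$, so $\varphi(z_0)<\varphi_0+1$ if $\eta$ is
small. By scale invariance, $z_0$ is a local minimum point of
$\psi|_V$. Let
$$
T=\{v:\nu\cdot v=0\},\qquad |\nu|=1,
$$
be the hyperplane given by Lemma \ref{singmin}. From here on all
functions are evaluated at $z_0$. Since $Q$ and
$\nabla P\cdot\nabla f$ vanish on $V$, the vector $\nabla P$ is
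isotropic and belongs to every limiting tangent hyperplane. Thus
\begin{equation}\label{zeta}
\zeta\cdot\zeta=0,\qquad \zeta\cdot\nu=0.
\end{equation}
Put
$$
\kappa=\eta A\,e^{A|h|^2},\qquad \omega=\kappa\,\overline h\,\nabla h,
$$
so that $\partial\psi=\ell-\zeta-\omega$ and
$|\omega|\lesssim\kappa|h|$. For fixed $A$ we have $\omega\to 0$ as
$\eta\to 0$, and we assume that $|\omega|\leq 1$. The first condition
in (\ref{conditions}) says that
\begin{equation}\label{lagrange}
\ell-\omega=\zeta+b\,\nu\qquad\text{for some }b\in\C.
\end{equation}

We claim that $\ell$ is almost contained in $T$. Multiplying
(\ref{lagrange}) by itself, by $\nu$ and by $\zeta$, and using
(\ref{null}) and (\ref{zeta}), we get
$$
b^2\,\nu\cdot\nu=\omega\cdot\omega-2\,\ell\cdot\omega,\qquad
\ell\cdot\nu=b\,\nu\cdot\nu+\omega\cdot\nu,\qquad
\ell\cdot\zeta=\omega\cdot\zeta .
$$
Since $|\nu\cdot\nu|\leq 1$, the first identity gives
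$|b\,\nu\cdot\nu|^2\leq|b^2\,\nu\cdot\nu|\lesssim|\omega|$. Note that
no lower bound for $|\nu\cdot\nu|$ is needed here. The other two
identities then yield
\begin{equation}\label{almost}
|\ell\cdot\nu|^2\lesssim|\omega|,\qquad
|\ell\cdot\zeta|\lesssim|\omega|.
\end{equation}

Now we test the second condition in (\ref{conditions}) with the vector
$$
v=\ell-(\ell\cdot\nu)\,\overline\nu\in T.
$$
By (\ref{kernel}) and (\ref{almost}),
$\Lev\varphi(z_0;v)\lesssim|v-\ell|^2\lesssim|\omega|$, so there is a
constant $C_1$ such that
\begin{equation}\label{loss}
\Lev\varphi(z_0;v)\leq C_1\kappa|h|.
\end{equation}
On the other hand, by (\ref{gradh}), (\ref{null}) and (\ref{almost}),
$$
\nabla h\cdot v=2P^{-2/m}(1-\rho\,\ell\cdot\zeta)+O(|\ell\cdot\nu|)
=2P^{-2/m}+O(|\omega|^{1/2}).
$$
Therefore, if $\eta$ is small enough,
\begin{equation}\label{gain}
|\nabla h\cdot v|^2\geq c_1,\qquad\text{where }\
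c_1=\min_K|P|^{-4/m}>0.
\end{equation}
Since $h$ is holomorphic, the Levi form of $\eta e^{A|h|^2}$ at $v$
equals $\kappa(1+A|h|^2)|\nabla h\cdot v|^2$. From (\ref{conditions}),
(\ref{loss}) and (\ref{gain}) we conclude that
$$
0\leq\Lev\psi(z_0;v)\leq\kappa\big(C_1|h|-c_1-c_1A|h|^2\big).
$$
If $A>(C_1/2c_1)^2$, the right-hand side is negative whatever the
value of $|h|$. This contradiction proves the proposition.
\end{proof}

\section{Proof of Theorem 1}

Proposition \ref{key} and a count of degrees give the classification
announced in the introduction.

\begin{prop}\label{classification}
Let $P$ be a nonzero real homogeneous polynomial of degree $m\geq 2$
in $\R^d$. Then $|\nabla P|^2$ divides $\triangle_\infty P$ if and
only if, after an orthogonal change of coordinates,
\begin{equation}\label{forms}
P=c\,x_1^m\qquad\text{or}\qquad P=c\,(x_1^2+\dots+x_j^2)^{m/2},
\end{equation}
where $c\in\R\setminus\{0\}$ and, in the second case, $m$ is even and
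$2\leq j\leq d$.
\end{prop}

\begin{proof}
The polynomials in (\ref{forms}) can be written as $P=c\,t^m$, where
$t=x_1$ and $j=1$ in the first case and
$t=(x_1^2+\dots+x_j^2)^{1/2}$ in the second. They satisfy
\begin{equation}\label{radial}
\frac{\triangle_\infty P}{|\nabla P|^2}=c\,m(m-1)\,t^{m-2},\qquad
\triangle P=c\,m(m+j-2)\,t^{m-2},
\end{equation}
and $t^{m-2}$ is a polynomial.

Conversely, suppose that $Q$ divides $\triangle_\infty P$. Let
$f_1,\dots,f_s$ be the distinct irreducible factors of $P$, with
degrees $d_i$ and multiplicities $k_i$, and let $n_i$ be the
multiplicity of $f_i$ in $Q$. By Lemma \ref{tangent} and Proposition
\ref{key}, $Q$ has no other irreducible factors. Hence
\begin{equation}\label{count}
\sum_{i=1}^s(2k_i-n_i)\,d_i=2\deg P-\deg Q=2,
\end{equation}
and each number $2k_i-n_i$ is $1$ or $2$ by Lemma
\ref{multiplicity}. It follows that $R=f_1\cdots f_s$ has degree $1$
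or $2$. Conjugation permutes the factors of $P$ up to constants, so we
can normalize $R$ to have real coefficients.

If $\deg R=1$, then $P$ is of the first type in (\ref{forms}). If
$\deg R=2$, then (\ref{count}) gives $n_i=2k_i-1$ for every $i$, so
$f_i$ divides $\nabla f_i\cdot\nabla f_i$ by Lemma \ref{multiplicity}.
Either $s=1$, or $f_1$ and $f_2$ are linear forms with isotropic
gradients. In the latter case they are not multiples of real forms, so
they are conjugate up to a constant and $k_1=k_2$. In both cases
$P=cR^k$ with $k=m/2$, and $Q$ is a constant multiple of $R^{2k-1}$.
Since $Q=c^2k^2R^{2k-2}\,\nabla R\cdot\nabla R$, we find that
$\nabla R\cdot\nabla R$ is a constant multiple of $R$. If
$R=x\cdot Mx$ with $M$ real and symmetric, this means that $M^2$ is a
multiple of $M$. All the nonzero eigenvalues of $M$ are then equal,
and $P$ is of the second type in (\ref{forms}).
\end{proof}

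\begin{lem}\label{homogeneous}
Let $1\leq p<\infty$, $p\neq 2$, and let $P$ be a nonzero real
homogeneous polynomial of degree $m\geq 2$ which satisfies
(\ref{plap}). Then $p=1$ and, after an orthogonal change of
coordinates, $P=c\,x_1^m$.
\end{lem}

\begin{proof}
Since $p\neq 2$, equation (\ref{plap}) shows that $|\nabla P|^2$
divides $\triangle_\infty P$. By Proposition \ref{classification} and
(\ref{radial}), the equation reduces to
$$
(p-1)(m-1)+(j-1)=0.
$$
Both terms are nonnegative, so $p=1$ and $j=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem 1}]
Let $u$ be a $p$-harmonic polynomial of degree $m\geq 2$. Equation
(\ref{plap}) holds in the nonempty open set $\{\nabla u\neq 0\}$, so
it is an identity between polynomials. Its terms of degree $3m-4$ say
that the homogeneous part of $u$ of degree $m$ also satisfies
(\ref{plap}). This contradicts Lemma \ref{homogeneous} and proves (a).

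In the situation of (b), $T(0)=u(x_0)$ and $T$ has no linear part. If
$T$ is not constant, let $P$ be the lowest nonzero homogeneous part of
$T-T(0)$ and let $m$ be its degree, so that $2\leq m\leq k$. Then
$$
\frac{u(x_0+rx)-u(x_0)}{r^m}\longrightarrow P(x)\qquad\text{as }r\to 0,
$$
locally uniformly in $\R^d$. A locally uniform limit of $p$-harmonic
functions is $p$-harmonic (\cite[Chapter 3]{HKM}), so $P$ contradicts
(a).

Finally, if $u$ is real analytic near a critical point, then its
Taylor series there is constant by (b). Together with the analyticity
of $u$ in $\{\nabla u\neq 0\}$, this gives the last assertion.
\end{proof}

\section{Proofs of Theorems 2 and 3}

\begin{proof}[\textbf{Proof of Theorem 2}]
Put $s=k+\alpha$ and $G=|\nabla u|^{1/(s-1)}$. Fix a closed ball $B$
whose concentric double $2B$ is contained in $\Omega$. The constants
below may depend on $u$, $B$, $d$, $p$, $k$ and $\alpha$.

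Suppose first that $u\in C^{k,\alpha}_{loc}(\Omega)$ and define
$$
N(x)=\max_{1\leq j\leq k}|D^ju(x)|^{1/(s-j)}.
$$
We claim that $N\lesssim G$ in $B$. Otherwise there are points
$x_i\in B$ such that $N_i=N(x_i)>0$ and
$\delta_i=|\nabla u(x_i)|/N_i^{s-1}\to 0$. Choose $\theta_i\in(0,1)$
with $\theta_i\to 0$ and $\delta_i/\theta_i^{k-1}\to 0$, and set
$$
r_i=\theta_iN_i,\qquad a_i=\max_{1\leq j\leq k}|D^ju(x_i)|\,r_i^j .
$$
Then $r_i\to 0$, because $N$ is bounded in $B$, and
$a_i\geq\theta_i^kN_i^s$. Hence
$$
\frac{r_i^s}{a_i}\leq\theta_i^\alpha\to 0,\qquad
\frac{r_i|\nabla u(x_i)|}{a_i}\leq\frac{\delta_i}{\theta_i^{k-1}}\to 0.
$$
By Taylor's formula, a subsequence of the $p$-harmonic functions
$\big(u(x_i+r_iy)-u(x_i)\big)/a_i$ converges locally uniformly in
$\R^d$ to a nonzero polynomial with no terms of degree $0$ or $1$.
This contradicts Theorem \ref{main} and proves the claim. In
particular $|D^2u|\lesssim G^{s-2}$, so
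$$
|\nabla G|\leq\frac{1}{s-1}\,G^{2-s}|D^2u|\lesssim 1
\qquad\text{in }B\cap\{G>0\}.
$$
Since $G$ is continuous and nonnegative, it is Lipschitz in $B$.

Conversely, let $M$ be a Lipschitz constant of $G$ in $2B$, so large
that $r(x)=G(x)/(2M)$ is less than the radius of $B$ for all $x\in B$.
If $x\in B$ and $G(x)>0$, then $\frac12G(x)\leq G\leq\frac32G(x)$ in
$B(x,r(x))$. The function
$$
y\longmapsto\frac{u(x+r(x)y)-u(x)}{r(x)\,|\nabla u(x)|}
$$
is thus $p$-harmonic in the unit ball, and the modulus of its gradient
lies between two positive constants. By the interior H\"older estimate
for the gradient and the Schauder estimates, its derivatives of order
at most $k+1$ at the origin are bounded independently of $x$. That is,
\begin{equation}\label{schauder}
|D^ju|\lesssim G^{s-j}\quad\text{in }B\cap\{G>0\},\qquad
1\leq j\leq k+1.
\end{equation}
For $1\leq j\leq k$, extend $D^ju$ by zero to $\{G=0\}$. By
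(\ref{schauder}), the extension is $O(|x-x_0|^{s-j})$ at every zero
$x_0$ of $G$ in the interior of $B$. It is therefore continuous at
$x_0$, and for $j<k$ it is differentiable there with derivative zero.
Hence $u$ is of class $C^k$ in the interior of $B$. Now let $x,y$ be
distinct interior points with $G(y)\leq G(x)$. If $|x-y|\geq r(x)$, we
use (\ref{schauder}) with $j=k$ to get
$$
|D^ku(x)-D^ku(y)|\lesssim G(x)^\alpha\lesssim|x-y|^\alpha.
$$
If $|x-y|<r(x)$, we use it with $j=k+1$ along the segment $[x,y]$ and
obtain the bound $G(x)^{\alpha-1}|x-y|\lesssim|x-y|^\alpha$.
\end{proof}

For Theorem \ref{minimal} we combine Lemma \ref{homogeneous} with the
blow-down argument of Fleming and De Giorgi, which was also applied to
polynomial solutions in \cite{Guo}. We need three classical facts (see
\cite{Gi}).
\begin{itemize}
\item[(i)] The subgraph of an entire solution of (\ref{MSE}) locally
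minimizes perimeter in $\R^{d+1}$.
\item[(ii)] If sets that locally minimize perimeter converge in
$L^1_{loc}$, then their perimeters converge to that of the limit in
every ball whose boundary is null for the perimeter measure of the
limit.
\item[(iii)] If $\Gamma$ is a smooth entire minimal graph through the
origin, then
$$
\Theta(R)=\frac{\mathcal H^d(\Gamma\cap B(0,R))}{\omega_dR^d}
$$
is nondecreasing and tends to $1$ as $R\to 0$, and it is constant only
if $\Gamma$ is a cone with vertex at the origin. Here $\omega_d$ is
the volume of the unit ball of $\R^d$.
\end{itemize}

\begin{proof}[\textbf{Proof of Theorem 3}]
Suppose that $u$ is a polynomial solution of (\ref{MSE}) of degree
$m\geq 2$. We may assume that $u(0)=0$. Let $P$ be the homogeneous
part of $u$ of degree $m$. Since $\triangle u$ has degree at most
$m-2<3m-4$, the terms of degree $3m-4$ in (\ref{MSE}) show that $P$
satisfies (\ref{plap}) with $p=1$. By Lemma \ref{homogeneous} we can
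take $P=c\,x_1^m$.

Let $E=\{(x,t):t<u(x)\}$ and $\Gamma=\partial E$. As $R\to\infty$, the
sets
$$
R^{-1}E=\{(x,t)\ :\ R^{1-m}t<R^{-m}u(Rx)\}
$$
converge in $L^1_{loc}$ to $\{c\,x_1^m>0\}\times\R$. Up to a null set,
this limit is empty, the whole space, or a half-space bounded by
$\{x_1=0\}$. By (i) and (ii), $\Theta(R)$ tends to $0$ or $1$ as
$R\to\infty$. By (iii), $\Theta\equiv 1$ and $\Gamma$ is a cone. Then
$u$ is positively homogeneous of degree one, which contradicts
$m\geq 2$.
\end{proof}

\begin{remark}
It is essential in Theorem \ref{main} that $u$ be real and scalar. The
complex polynomial $(x_1+ix_2)^{m-1}x_3$ satisfies (\ref{plap}) for
every $p$, if $|\nabla u|^2$ is read as $\nabla u\cdot\nabla u$. The
polynomial map $U(z)=|z|^2z^3$ of the plane into itself solves the
system $\operatorname{div}(|DU|^{p-2}DU)=0$ for $p=6/5$.
\end{remark}

\begin{remark}
Let $p\neq 2$. By Theorem \ref{main}, if a $p$-harmonic function is of
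class $C^k$ near a critical point, then (\ref{AMVP}) holds there with
error $o(r^k)$. If it is of class $C^\infty$, it is constant to
infinite order at that point. A nonconstant smooth $p$-harmonic
function with a critical point would therefore disprove strong unique
continuation. Our argument does not decide whether strong unique
continuation holds for $d\geq 3$, nor whether (\ref{AMVP}) holds at
every point when $d\geq 3$ and $p<2$.
\end{remark}

\end{document}
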